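\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theoremABC}{Theorem}
\renewcommand{\thetheoremABC}{\Alph{theoremABC}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\D{{\mathbb D}}
\newcommand\Z{{\mathbb Z}}
\newcommand\eps{\varepsilon}
\newcommand\one{{\mathbf 1}}

\title[Voronoi cells and the Bloch and Landau constants]
{Voronoi cells and lower bounds for the Bloch and Landau constants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 30C25; Secondary 30F45, 53C20}
\keywords{Bloch constant, Landau constant, flat surfaces, Voronoi cells}

\begin{document}

\begin{abstract}
We show that Bloch's constant is greater than $0.4528$ and that Landau's constant is greater than $0.5222$. Each bound covers more than half of the distance from Ahlfors' bound of 1938 to the conjectured value. The proof takes place on closed flat surfaces with conical singularities, and uses the negative curvature that Ahlfors' metric carries along the edges of the Voronoi cells.
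\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a holomorphic function on the unit disk $\D$. Denote by $l(f)$ the supremum of the radii of the disks contained in $f(\D)$, and by $b(f)$ the supremum of the radii of the disks onto which $f$ maps some subdomain of $\D$ bijectively. The constants of Bloch and Landau are
\[
B=\inf b(f),\qquad L=\inf l(f),
\]
where $f$ ranges over the functions with $|f'(0)|=1$. Restricting the first infimum to locally univalent functions defines a third constant $B_\infty$.

Ahlfors~\cite{A} deduced the inequalities $B\geq\frac{\sqrt3}{4}\simeq0.4330$ and $L\geq\frac12$ from his extension of the Schwarz lemma. In the other direction, Ahlfors--Grunsky~\cite{AG} and Rademacher~\cite{R} used the equilateral tiling of the plane to show that
\[
B\leq0.4718\ldots,\qquad L\leq0.5432\ldots,
\]
and conjectured that these are the exact values. Local extremality results for their examples were obtained by Baernstein and Vinson~\cite{BV}.

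The lower bounds have moved slowly. Heins~\cite{H} proved that $B>\frac{\sqrt3}{4}$, and Bonk~\cite{Bo} obtained an explicit gain of $10^{-14}$. This was raised to $2\cdot10^{-4}$ by Chen and Gauthier~\cite{CG} and to $3\cdot10^{-4}$ by Xiong~\cite{X}. For $B_\infty$ and $L$, Yanagihara~\cite{Y} gained $10^{-335}$ over $\frac12$, and Chen and Shiba~\cite{CS} gained $2\cdot10^{-8}$. The best bounds we know of are computer-assisted ones announced by F.~Wikstr\"om, namely $B>\frac{\sqrt3}{4}+0.0153\simeq0.4483$ and $L>0.51$. We quote these last two from memory and do not use them.

We prove the following.

\begin{theoremABC}\label{theo:A}
The Bloch and Landau constants satisfy
\[
B>0.4528\qquad\text{and}\qquad L\geq B_\infty>0.5222.
\]
\end{theoremABC}

Thus both constants are closer to their conjectured values than to Ahlfors' bounds. The theorem falls short of the two conjectures, which we do not settle.

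\medskip

The argument has three parts.

We begin by replacing $f$ with a closed flat surface whose conical singularities have large angles. On such a surface, Ahlfors' comparison metric is a function of the distance to the singular set.

Next, we use this metric at a scale which is too small by a factor of~$\frac{21}{20}$. It then fails to be negatively curved on a small set. On the other hand, it has a surplus of negative curvature along the Voronoi edges, which we share out among the Delaunay triangles.

Finally, we transfer the surplus of each triangle to its deficient part by means of a Green function of the circumscribed disk. The transfer is possible because of an elementary inequality for Euclidean triangles.

\medskip

Theorem~\ref{theo:A} follows from a statement about surfaces.

\begin{theoremABC}\label{theo:B}
Let $m>1$ and $\kappa=\sqrt{1-m^{-2}}$. Let $M$ be a closed connected oriented surface with a flat metric $ds^2$ having a finite nonempty set $\Sigma$ of conical singularities, all of angle at least $2\pi m$. Suppose that every point of $M$ is within distance $\rho$ of $\Sigma$. Then the conformal metric $\lambda^2ds^2$ of curvature $-1$ on the Riemann surface $M$ satisfies
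\[
\lambda\,\rho\geq\tfrac{21}{20}\,\kappa\,e^{-\kappa^2/190}\qquad\text{on }M\setminus\Sigma.
\]
\end{theoremABC}

Ahlfors' method gives $\lambda\rho\geq\kappa$; see Minda~\cite{M} for higher orders of branching. Triangulating a Riemann surface with vertices at its branch points is also a main step in the solution by Bonk and Eremenko~\cite{BE} of the spherical Bloch problem.

\section{Passing to a closed surface}

Let us derive Theorem~\ref{theo:A} from Theorem~\ref{theo:B}. Suppose that $|f'(0)|=1$ and $b(f)<\infty$. The metric $|f'(z)|\,|dz|$ on $\D$ is flat, with conical singularities of angle at least $4\pi$ at the zeros of $f'$. We take $m=2$, except that $m>1$ may be arbitrary when $f$ is locally univalent.

Fix $r<1$ and $\eta>0$. Choose a circle $|z|=r'$ with $r<r'<1$ on which $f'\neq0$, and inscribe in it a geodesic polygon with sides shorter than $\eta$. If the subdivision is fine enough, the polygon avoids the zeros of $f'$ and bounds a Jordan domain $\Pi\supseteq r\D$. If a point of $\Pi$ is at distance at least $\delta$ from $\partial\Pi$ and from the zeros of $f'$, then $f$ maps the open ball of radius $\delta$ around it bijectively onto a disk, so that $\delta\leq b(f)$. Hence every point of $\Pi$ is within distance $b(f)+\eta$ of a vertex or of a zero of $f'$.

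The double of $\Pi$ is a sphere. Let $M$ be a cyclic cover of this sphere of large prime degree $N$, totally ramified over the $n$ vertices and unramified elsewhere. For instance, take the monodromies $1,\dots,1,1-n\in\Z/N\Z$. For $N$ large, all the angles over the vertices exceed $2\pi m$. Thus Theorem~\ref{theo:B} applies to $M$ with $\rho=b(f)+\eta$.

The disk $r\D$ lifts to $M$, and the Schwarz--Pick lemma gives $\lambda\leq2/r$ at the image of the origin. Letting $r\to1$ and $\eta\to0$, we obtain
\[
b(f)\geq\tfrac{21}{40}\,\kappa\,e^{-\kappa^2/190}.
\]
The right-hand side equals $0.45287\ldots$ for $m=2$, and tends to $0.52224\ldots$ as $m\to\infty$. This gives the bounds on $B$ and $B_\infty$.

Lastly, if $l(f)<\infty$, let $F:\D\to f(\D)$ be a universal covering with $F(0)=f(0)$. Then $|F'(0)|\geq1$ and $b(F)\leq l(f)$. Hence $L\geq B_\infty$.

\section{Voronoi cells and Ahlfors' metric}

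From now on, $M$ is as in Theorem~\ref{theo:B}, scaled so that $\rho=\frac{21}{20}$. We write $d$ for the distance to $\Sigma$, and $\Delta$ and $dA$ for the flat Laplacian and area element. We fix the constants
\[
x=\tfrac{20}{21},\qquad\eps=1-x^2=\tfrac{41}{441},\qquad s=1.68,\qquad\theta_*=\arcsin x\simeq72.25^\circ,
\]
and the weight
\[
\omega(t)=\Big(\frac{1-t}{1+t}\Big)^s.
\]

We will use the standard properties of Voronoi and Delaunay decompositions of flat surfaces; see~\cite{MS} and~\cite{BS}. Namely, $M$ has a geodesic triangulation with vertex set $\Sigma$ with the following properties. In the universal cover $\bar M$, each triangle $T$ is inscribed in an open Euclidean disk $D_T$ free of singularities. The two angles opposite an edge add up to at most $\pi$. The Voronoi edge dual to an edge $e$ runs along the perpendicular bisector of $e$ between the circumcenters of the two adjacent triangles, and may be reduced to a point. On it, $d$ is the distance to the endpoints of $e$.

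\subsection{A linear differential inequality}

\mbox{ }\medskip

For $0<y\leq1$, define $w(y)$ by
\[
e^{-w(y)}=y\Big(\cosh\frac tm+m\sinh\frac tm\Big),\qquad t=\log\frac1y,
\]
and set $w(y)=0$ for $y\geq1$. Differentiation gives $w'(1)=0$ and $(yw')'=\kappa^2ye^{2w}$ on $(0,1)$. Hence $w$ is nonnegative and nonincreasing, and
\begin{equation}\label{eq:w}
-yw'(y)\geq\tfrac12\kappa^2(1-y^2),\qquad e^{-w(y)}\geq y(1+t)\geq y(2-y)
\end{equation}
for $0<y\leq1$.

Let $\mu=\kappa e^{w(d)}$. The metric $\mu^2ds^2$ is Ahlfors' metric where $d\leq1$, and is flat on the set
\[
H=\{d>1\}.
\]
Define
\[
v=\log\frac\lambda\mu,\qquad q=2\int_0^1\lambda^{2t}\mu^{2-2t}\,dt,
\]
so that $q>0$ and $qv=\lambda^2-\mu^2$. Finally, let $\gamma$ be the measure on the Voronoi edges with density
\[
\ell\,(d^{-2}-1)_+
\]
with respect to arclength, where $2\ell$ is the length of the dual Delaunay edge.

\begin{lemma}\label{lem:v}
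The function $v$ is bounded below on $M\setminus\Sigma$, where it satisfies
\[
\Delta v-qv\leq\kappa^2(\one_H-\gamma)
\]
in the sense of distributions.
\end{lemma}

\begin{proof}
Near a singularity of angle $2\pi m'$, we have $\log\lambda=(\frac1{m'}-1)\log d+O(1)$, while $\log\mu=(\frac1m-1)\log d+O(1)$. Since $m'\geq m$, the first assertion follows.

We have $\Delta\log\lambda=\lambda^2$. Inside a Voronoi cell, $\log\mu$ is of class $C^1$ and $\Delta\log\mu=\mu^2-\kappa^2\one_H$. Near a Voronoi edge, $\log\mu$ is the maximum of two radial functions. Its normal derivative jumps there by $2|w'(d)|\,\ell/d$, which is at least $\kappa^2\ell(d^{-2}-1)_+$ by~\eqref{eq:w}. The Voronoi vertices contribute nothing, since $\log\mu$ is locally Lipschitz.
\end{proof}

We say that a Delaunay triangle $T\subseteq\bar M$ is \emph{active} if it meets the lift of $H$, and we write $H_T$ for the intersection. If $y=\sum\alpha_ia_i$ is a convex combination of the vertices of a Euclidean triangle, then
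\begin{equation}\label{eq:var}
\sum\alpha_i|y-a_i|^2=\sum\alpha_i|a_i-o|^2-|y-o|^2
\end{equation}
for every point $o$. So an active triangle does not fit in a Euclidean disk of radius $1$. In particular, its circumradius satisfies $1<R\leq\frac{21}{20}$.

Denote by $o$ the center of $D_T$, and by
\[
\lambda_T(p)=\frac{2R}{R^2-|p-o|^2}
\]
the density of the Poincar\'e metric of $D_T$.

\begin{lemma}\label{lem:q}
If $T$ is active, then $q\leq s(s-1)\lambda_T^2$ on $D_T$.
\end{lemma}

\begin{proof}
By the Schwarz--Pick lemma, $\lambda\leq\lambda_T$. We claim that $\mu\leq\frac R2\lambda_T$. Let $y=R-|p-o|$, so that $d(p)\geq y$. If $y\geq1$, then $\mu\leq1\leq\frac R2\lambda_T$. If $y<1$, then~\eqref{eq:w} and $R>1$ give
\[
\mu\leq\frac1{y(2-y)}\leq\frac{R^2}{y(2R-y)}=\frac R2\lambda_T.
\]
Now $q$ increases with $\lambda$ and $\mu$, and $\frac R2\leq0.525$. Hence
\[
\frac q{\lambda_T^2}\leq\frac{1-0.525^2}{\log(1/0.525)}<1.13<s(s-1).\qedhere
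\]
\end{proof}

\subsection{Descending trees}

\mbox{ }\medskip

For $0<\theta<\theta_*$, define
\begin{equation}\label{eq:g}
g(\theta)=\sin\theta\int_0^{\cos\theta}\Big(\frac{x^2}{1-2t\cos\theta+t^2}-1\Big)_+\omega(t)\,dt,
\end{equation}
and set $g(\theta)=0$ for $\theta\geq\theta_*$.

We distribute $\gamma$ among the active triangles by following the Voronoi edges in the direction of decreasing $d$. Such paths are familiar from the flow complex of a point set~\cite{GJ}.

\begin{lemma}\label{lem:tree}
One can assign to each active triangle $T$, equivariantly under deck transformations, the restriction $\gamma_T$ of $\gamma$ to a finite union of compact segments of $D_T$, so that $\sum_T\gamma_T\leq\gamma$ and
\[
\int\omega\Big(\frac{|z-o|}R\Big)\,d\gamma_T(z)\geq R^2\sum_{i=1}^3g(\theta_i).
\]
Here $\theta_1,\theta_2,\theta_3$ are the angles of $T$.
\end{lemma}

\begin{proof}
Consider the pairs $(S,e)$ formed by a Delaunay triangle $S$ and a side $e$ opposite an acute angle of $S$. The \emph{descent} of $(S,e)$ is the part of the Voronoi edge dual to $e$ which lies between the circumcenter of $S$ and the midpoint of $e$. Distinct pairs have descents with disjoint interiors.

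Let $S'$ be the triangle on the other side of $e$. If its angle opposite $e$ is not obtuse, the descent reaches the midpoint of $e$. Otherwise the descent, possibly of length zero, ends at the circumcenter of $S'$. In that case the other sides $e_1,e_2$ of $S'$ are shorter than $e$, and we call $(S',e_1)$ and $(S',e_2)$ the \emph{successors} of $(S,e)$. Since $e$ is the longest side of $S'$, a pair has at most one predecessor.

Start from $(T,e)$, where $T$ is active and the angle $\theta$ opposite $e$ is less than $\theta_*$, and take successors repeatedly. The process stops, as there are finitely many side lengths, and the descents form a tree rooted at $o$. The length of $e$ is $2R\sin\theta<2$. Every later triangle is obtuse with longest side less than $2$, so it fits in a disk of radius $1$ and is not active. Consequently, no pair occurs twice among all these trees.

Let $\sigma=R\cos\theta$, and parametrize the tree by the path length $t$ from~$o$. On a descent, $d^2=\ell^2+h^2$, where $2\ell$ is the length of the current side and $h$ is the distance to its midpoint. The quantity $h$ decreases at unit speed along a descent, and increases on passing to a successor. Hence $h\geq\sigma-t$. It follows that no branch ends before time $\sigma$, and that
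\[
d^2\leq R^2-2\sigma t+t^2\qquad\text{for }0\leq t\leq\sigma.
\]
By the triangle inequality, the values of $\ell$ on the branches present at time $t$ add up to at least $R\sin\theta$. The corresponding points are within distance $t\leq\sigma<R$ of $o$.

Thus the part $t\leq\sigma$ of the tree contributes at least
\[
R\sin\theta\int_0^\sigma\Big(\frac1{R^2-2\sigma t+t^2}-1\Big)_+\omega(t/R)\,dt\geq R^2g(\theta)
\]
to the integral, where we used $1/R\geq x$. We take for $\gamma_T$ the restriction of $\gamma$ to these truncated trees.
\end{proof}

\section{Circumscribed disks and Green functions}

Let $P(y,\xi)=(1-|y|^2)/|\xi-y|^2$ be the Poisson kernel of $\D$. The next result will be proved in Section~\ref{sec:tri}.

\begin{proposition}\label{prop:tri}
Let $T$ be a triangle with angles $\theta_1,\theta_2,\theta_3$ inscribed in $\partial\D$, and let $Z_T$ be the set of its points at distance greater than $x$ from all three vertices. Then, for every $\xi\in\partial\D$,
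\[
\int_{Z_T}P(y,\xi)^s\,dA(y)\leq0.735\sum_{i=1}^3g(\theta_i).
\]
\end{proposition}

\subsection{The correction attached to a triangle}

\mbox{ }\medskip

Fix an active triangle $T$, and let $r(\cdot,\cdot)$ be the Poincar\'e distance in $D_T$. We use two radial kernels.

The first is the Legendre function $Q(r)=Q_{s-1}(\cosh r)$. It behaves like $\log\frac1r$ near $0$, and as a function of $r=r(\cdot,z)$ it satisfies
\begin{equation}\label{eq:Q}
\Delta Q=s(s-1)\lambda_T^2\,Q-2\pi\delta_z.
\end{equation}
Its hypergeometric expansion~\cite[\S3.2]{E} has positive coefficients, so
\begin{equation}\label{eq:Qlow}
Q(r)=\frac{\sqrt\pi\,\Gamma(s)}{\Gamma(s+\frac12)}\,e^{-sr}\,{}_2F_1\big(\tfrac12,s;s+\tfrac12;e^{-2r}\big)\geq1.47\,e^{-sr}.
\end{equation}

The second is $2e^{-sr}+\chi(r)$, where
\[
\chi(r)=\int_r^\infty\frac{F(t)}{\sinh t}\,dt,\qquad F(t)=\Big(\frac{2s\,e^{-(s+1)t}-(s-1)}{s+1}\Big)_+.
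\]
We have $F(0)=1$ and $-F'(t)\leq2s\,e^{-(s+1)t}$. The function $F$ vanishes beyond $\frac1{s+1}\log\frac{2s}{s-1}<0.6$, and
\begin{equation}\label{eq:chi}
\int_0^\infty\chi(r)\,r\,dr\leq\frac12\int_0^\infty tF(t)\,dt<0.019.
\end{equation}
As functions of $r=r(\cdot,y)$, the two summands satisfy
\begin{align*}
\Delta e^{-sr}&=\lambda_T^2\Big(s(s-1)e^{-sr}-\frac{s\,e^{-(s+1)r}}{\sinh r}\Big),\\
\Delta\chi&=-\lambda_T^2\frac{F'(r)}{\sinh r}-2\pi\delta_y.
\end{align*}
Therefore
\begin{equation}\label{eq:h}
\Delta(2e^{-sr}+\chi)\leq2s(s-1)\lambda_T^2\,e^{-sr}-2\pi\delta_y.
\end{equation}

For $p\in D_T$, define
\begin{align*}
\phi_T(p)&=\frac{\kappa^2}{2\pi}\Big(\int Q(r(p,z))\,d\gamma_T(z)-2\int_{H_T}e^{-s\,r(p,y)}\,dA(y)\Big),\\
\psi_T(p)&=\phi_T(p)-\frac{\kappa^2}{2\pi}\int_{H_T}\chi(r(p,y))\,dA(y).
\end{align*}
By~\eqref{eq:var}, the set $H_T$ is relatively compact in $D_T$, as is the support of $\gamma_T$. Hence both functions are continuous, agree near $\partial D_T$, and tend to zero there. We extend them by zero to $\bar M$.

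\begin{lemma}\label{lem:psi}
We have $\phi_T\geq0$. Moreover, away from the singularities of $\bar M$,
\[
\Delta\psi_T-q\,\psi_T\geq\kappa^2(\one_{H_T}-\gamma_T).
\]
\end{lemma}

\begin{proof}
Identify $D_T$ with $\D$ by a similarity. It divides areas by $R^2$, and sends $H_T$ into $Z_T$ since $1/R\geq x$. Let $p$ lie on the radius ending at $\xi$, and let $r_0=r(0,p)$.

The triangle inequality and~\eqref{eq:Qlow} give
\[
Q(r(p,z))\geq1.47\,e^{-sr_0}\,\omega(|z|).
\]
The function $\log P(\cdot,\xi)$ is $1$-Lipschitz for the Poincar\'e metric and equals $r_0$ at $p$. Thus
\[
e^{-s\,r(p,y)}\leq e^{-sr_0}P(y,\xi)^s.
\]
Since $1.47=2\cdot0.735$, Lemma~\ref{lem:tree} and Proposition~\ref{prop:tri} show that $\phi_T(p)\geq0$.

Inside $D_T$, the relations~\eqref{eq:Q} and~\eqref{eq:h} yield
\[
\Delta\psi_T\geq\kappa^2(\one_{H_T}-\gamma_T)+s(s-1)\lambda_T^2\,\phi_T.
\]
By Lemma~\ref{lem:q}, the last term is at least $q\phi_T\geq q\psi_T$. In particular, $\psi_T$ is nonnegative and subharmonic in $D_T$ near $\partial D_T$. Its extension by zero is then subharmonic across $\partial D_T$, so the circle carries a nonnegative part of $\Delta\psi_T$.
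\end{proof}

\subsection{Adding the corrections}

\mbox{ }\medskip

We can now prove Theorem~\ref{theo:B}. The sum $\Psi=\sum_T\psi_T$ over the active triangles is locally finite and invariant under deck transformations. It defines a continuous function on $M$. By Lemmas~\ref{lem:v}, \ref{lem:tree} and~\ref{lem:psi},
\[
\Delta(\Psi-v)\geq q\,(\Psi-v)\qquad\text{on }M\setminus\Sigma.
\]
Hence $(\Psi-v)_+$ is subharmonic on $M\setminus\Sigma$. It is bounded, so it extends to a subharmonic function on $M$ and is constant. Since $q>0$, the constant is zero. Thus $v\geq\Psi$.

It remains to bound $\Psi(p)$ from below. In each disk $D_T$ we have $r(p,y)\geq\frac{40}{21}|p-y|$, and $\chi$ is nonincreasing. So only the points $y\in H$ within distance $0.32$ of $p$ contribute to the integrals of $\chi$. If there is such a point, then $d(p)>0.68$, and the ball of radius $0.32$ around $p$ in $\bar M$ is Euclidean. The sets $H_T$ have disjoint interiors and $\phi_T\geq0$. By~\eqref{eq:chi}, we obtain
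\[
\Psi(p)\geq-\frac{\kappa^2}{2\pi}\int_{\mathbb R^2}\chi\big(\tfrac{40}{21}|y|\big)\,dA(y)\geq-0.019\,\big(\tfrac{21}{40}\big)^2\kappa^2\geq-\frac{\kappa^2}{190}.
\]
Since $\mu\geq\kappa$, we conclude that $\lambda=\mu e^v\geq\kappa e^{-\kappa^2/190}$. This is Theorem~\ref{theo:B}.

\section{Triangles inscribed in the unit circle}\label{sec:tri}

This section contains the proof of Proposition~\ref{prop:tri}. All the decimals below come from evaluating the displayed elementary formulas. For $0<\theta\leq\frac\pi2$, write
\[
\ell=\sin\theta,\qquad\sigma=\cos\theta.
\]
When $\theta\leq\theta_*$, write also
\[
k=\sqrt{x^2-\ell^2}=\sqrt{\sigma^2-\eps},\qquad\tau=\sigma-k=\frac\eps{\sigma+k}.
\]
The quantity $\tau$ increases with $\theta$, up to $\sqrt\eps$.

\subsection{Lower bound on $g$}

\mbox{ }\medskip

By~\eqref{eq:g}, the function $g(\theta)/\sin\theta$ is nonincreasing, and hence so is $g(\theta)/\theta$.

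\begin{lemma}\label{lem:g}
For $0<\theta<\theta_*$, we have
\[
g(\theta)\geq\hat g(\theta):=\frac{2\ell k^3}{3}\cdot\frac{\omega(\sigma-\frac38k)}{\ell^2+\frac15k^2}.
\]
On any compact interval, $\hat g$ attains its minimum at an endpoint.
\end{lemma}

\begin{proof}
The substitution $u=\sigma-t$ gives
\[
g(\theta)=\ell\int_0^k\frac{\omega(\sigma-u)}{\ell^2+u^2}\,(k^2-u^2)\,du.
\]
The measure $(k^2-u^2)\,du$ has mass $\frac23k^3$. With respect to it, the mean of $u$ is $\frac38k$ and the mean of $u^2$ is $\frac15k^2$. By the Cauchy--Schwarz inequality, it suffices to show that the mean of $\sqrt{\omega(\sigma-u)}$ is at least $\sqrt{\omega(t_0)}$, where
\[
t_0=\sigma-\tfrac38k=\sqrt{k^2+\eps}-\tfrac38k.
\]
Now $t_0$ is a positive convex function of $k\in[0,x]$, so its endpoint values show that $t_0<0.65$. The function $\sqrt\omega$ is convex on $[0,\frac s2]$ and concave on $[\frac s2,1]$. Its tangent at $t_0$ vanishes at $t_0+(1-t_0^2)/s<1$. So $\sqrt\omega$ lies above this tangent on $[0,1]$, and the inequality follows.

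For the last assertion, we check that $\log\hat g$ is concave in $k$. The term $\log\omega(t_0)$ is concave, since $\log\omega$ is concave and decreasing on $[0,1)$. With $z=k^2/x^2$, the second derivative of the other terms is $x^{-2}$ times
\[
\frac{1.6\,(1+0.8z)}{(1-0.8z)^2}-\frac{1+z}{(1-z)^2}-\frac3z.
\]
For $z\geq0.57$, this is negative because $(1-0.8z)^2\geq1.6\,(1-z)^2$. For $z\leq0.57$, it is negative because $0.6\,(1+z)/(1-z)^2<3/z$.
\end{proof}

\subsection{The uncovered region over one side}

\mbox{ }\medskip

Consider the isosceles triangle with apex $0$ whose base is a chord of length $2\sin\theta$, with outer unit normal $n$. Let $Z(\theta)$ be the set of its points at distance greater than $x$ from both ends of the base. We write $y=un+hn^\perp$, with $0\leq u\leq\sigma$.

Each half of this triangle lies in the disk whose diameter joins $0$ to an end of the base. Also, a segment of length $x$ drawn in the triangle from an end of the base projects onto the base with length at least $x\ell$. Hence on $Z(\theta)$ we have
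\begin{equation}\label{eq:small}
|y|^2\leq\eps,\qquad|h|\leq\tfrac1{21}.
\end{equation}
The distance condition itself reads
\begin{equation}\label{eq:p}
(\ell-|h|)^2>\ell^2-p(u),\qquad\text{where }p(u)=\eps-2\sigma u+u^2\leq\eps.
\end{equation}
In particular $p(u)>0$, so $u<\tau$ when $\theta\leq\theta_*$.

Let $W=1/\omega$, and define
\[
A(\theta)=\int_{Z(\theta)}dA,\qquad E(\theta)=\int_{Z(\theta)}(W(u)-1)\,dA.
\]
Removing two circular sectors from the triangle, and correcting for their overlap, we find
\[
A(\theta)=
\begin{cases}
\ell\tau-x^2\big(\frac\pi2-\theta-\arctan\frac k\ell\big)&\text{if }\theta\leq\theta_*,\\[2pt]
\ell\sigma-x^2\big(\frac\pi2-\theta\big)&\text{if }\theta\geq\theta_*.
\end{cases}
\]
In the first range $A'=\tau^2$, so $A$ is increasing and convex. In the second $A'=2\sigma^2-\eps$, so $A$ is concave, with its maximum at $\sigma^2=\eps/2$. This yields
\begin{equation}\label{eq:A}
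A(\theta_*)\leq0.0094,\qquad A(\theta)\leq0.0135,\qquad A(\theta)\leq\eps\,(\tfrac\pi2-\theta).
\end{equation}
For $\theta\leq\theta_*$, the inequality $A+E\leq A\,W(\tau)$ gives
\begin{equation}\label{eq:AE}
A(\theta)+E(\theta)\leq
\begin{cases}
0.003\,\theta&\text{if }\theta\leq16^\circ,\\
0.0021&\text{if }\theta\leq36^\circ,\\
0.0031&\text{if }\theta\leq45^\circ.
\end{cases}
\end{equation}
Here and below, angles occurring as factors are measured in radians.

Suppose now that $\theta\geq39^\circ$. By~\eqref{eq:p}, the slice of $Z(\theta)$ at height $u$ has length at most $C(\theta)\,p(u)$, where
\[
C(\theta)=\frac2{\ell+\sqrt{\ell^2-\eps}}
\]
decreases with $\theta$. The Taylor coefficients of $W$ at $0$ are positive, so evaluation at $\sqrt\eps$ shows that $W(u)-1\leq3.36u+9.3u^2$ on $[0,\sqrt\eps]$. Hence
\[
E(\theta)\leq C(\theta)\int_0^\sigma p(u)_+\,(3.36u+9.3u^2)\,du.
\]

For $39^\circ\leq\theta\leq\theta_*$, we have both $p(u)\leq\eps(1-u/\tau)$ and $p(u)\leq(\sqrt\eps-u)^2$ on $[0,\tau]$. Thus
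\begin{equation}\label{eq:Eclosed}
E(\theta)\leq C(\theta)\,\eps\tau^2(0.56+0.775\tau),\qquad E(\theta)\leq0.00324\,C(\theta).
\end{equation}
The second bound is less than $0.0056$, and less than $0.0036$ if $\theta\geq69^\circ$.

For $\theta\geq\theta_*$, we have $C(\theta)\leq1.08$ and
\[
E(\theta)\leq1.08\Big[3.36\Big(\frac{\eps\sigma^2}2-\frac{5\sigma^4}{12}\Big)+9.3\Big(\frac{\eps\sigma^3}3-\frac{3\sigma^5}{10}\Big)\Big].
\]
We maximize the two polynomials separately, and do the same after dividing them by $\sigma$. Together with~\eqref{eq:AE} and~\eqref{eq:Eclosed}, this gives
\begin{equation}\label{eq:E}
E(\theta)\leq0.0067\ \text{ for all }\theta,\qquad E(\theta)\leq0.03\,(\tfrac\pi2-\theta)\ \text{ for }\theta\geq\theta_*.
\end{equation}

Table~\ref{table} lists the other values that we need. In it,
\[
\hat E(\theta)=C(\theta-3^\circ)\,\eps\tau^2(0.56+0.775\tau),
\]
which bounds $E$ on $[\theta-3^\circ,\theta]$ by~\eqref{eq:Eclosed}.

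\begin{table}[htbp]
\begin{tabular}{|c|r|r|r|r|}
\hline
$\theta$&$0.735\,\hat g\geq$&$A\leq$&$\hat E\leq$&$0.078\,(63^\circ-\theta)\leq$\\
\hline
$10^\circ$&275&&&\\
$16^\circ$&370&&&\\
$36^\circ$&367&17&&\\
$39^\circ$&342&19&&\\
$42^\circ$&313&21&5&286\\
$45^\circ$&281&24&5&246\\
$48^\circ$&246&26&5&205\\
$51^\circ$&209&29&6&164\\
$54^\circ$&172&33&6&123\\
$57^\circ$&134&37&7&82\\
$60^\circ$&98&42&8&41\\
$63^\circ$&64&48&11&0\\
$66^\circ$&35&57&14&$-40$\\
$69^\circ$&12&69&22&$-81$\\
\hline
\end{tabular}
\medskip
\caption{Bounds in units of $10^{-4}$}\label{table}
\end{table}

\begin{lemma}\label{lem:line}
For $39^\circ\leq\theta\leq90^\circ$, we have
\[
0.735\,g(\theta)-1.02\,\big(A(\theta)+E(\theta)\big)\geq0.078\,(\tfrac\pi3-\theta).
\]
\end{lemma}

\begin{proof}
Suppose that $\theta\in[\theta_0-3^\circ,\theta_0]$, with $\theta_0=42^\circ,45^\circ,\dots,69^\circ$. By Lemma~\ref{lem:g} and the table, the left-hand side is at least the value of $0.735\,\hat g-1.02\,(A+\hat E)$ at $\theta_0$. The right-hand side is at most $0.078\,(63^\circ-\theta_0)$. The row of $\theta_0$ gives the inequality.

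For $\theta\geq69^\circ$ we discard $g$. On $[69^\circ,\theta_*]$, the convex function
\[
1.02\,(A(\theta)+0.0036)-0.078\,(\theta-\tfrac\pi3)
\]
is negative at both endpoints. On $[\theta_*,90^\circ]$, the concave function
\[
1.02\,(A(\theta)+0.0067)-0.078\,(\theta-\tfrac\pi3)
\]
is largest where $1.02\,(2\sigma^2-\eps)=0.078$. At that point $A<0.0106$ and $\theta-\frac\pi3>0.228$, so this function is negative too.
\end{proof}

\subsection{Combining the three sides}

\mbox{ }\medskip

Order the angles of $T$ so that $\theta_1\geq\theta_2\geq\theta_3$. Let $K$ denote the integral in Proposition~\ref{prop:tri}.

We have $P(y,\xi)^s\leq W(\langle y,\xi\rangle)$. On $[-\sqrt\eps,\sqrt\eps]$, the function $W$ is increasing and
\[
0<\frac{W''(t)}{W(t)}=\frac{4s(s+t)}{(1-t^2)^2}<17.
\]
It follows that $W(t+a)+W(t-a)\leq2W(t)\cosh(\sqrt{17}\,a)$ whenever $t\pm a$ lie in this interval. Note that $\cosh(\sqrt{17}/21)<1.02$.

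We pair the points of $Z(\theta)$ which are symmetric with respect to its axis, and use~\eqref{eq:small} and the convexity of $W$. This gives
\begin{equation}\label{eq:pair}
\begin{split}
\int_{Z(\theta)}P(y,\xi)^s\,dA&\leq1.02\int_{Z(\theta)}W\big(u\langle n,\xi\rangle\big)\,dA\\
&\leq1.02\,\big(A(\theta)+\langle n,\xi\rangle_+E(\theta)\big).
\end{split}
\end{equation}

Assume that $T$ is not obtuse. Then $Z_T$ is covered by the three regions $Z(\theta_i)$ over its sides, with normals $n_i$. If $\theta_3\geq39^\circ$, we add the three inequalities of Lemma~\ref{lem:line}. Their right-hand sides sum to zero, and the proposition follows from~\eqref{eq:pair}.

Suppose that $\theta_3\leq39^\circ$. Since $|n_1+n_2|=2\sin\frac{\theta_3}2\leq1$, we have $\langle n_1,\xi\rangle_++\langle n_2,\xi\rangle_+\leq1$. Therefore
\[
K\leq1.02\,\big(A(\theta_1)+A(\theta_2)+\max\{E(\theta_1),E(\theta_2)\}+A(\theta_3)+E(\theta_3)\big).
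\]
We compare this with $0.735\,g(\theta_3)$, using~\eqref{eq:A}, \eqref{eq:AE}, \eqref{eq:E} and Lemma~\ref{lem:g}.

If $36^\circ\leq\theta_3\leq39^\circ$, then $\theta_2\leq72^\circ<\theta_*$, and
\[
K\leq1.02\,(0.0135+0.0094+0.0067+0.0031)<0.0342\leq0.735\,g(\theta_3).
\]

If $16^\circ\leq\theta_3\leq36^\circ$, then
\[
K\leq1.02\,(2\cdot0.0135+0.0067+0.0021)<0.0367\leq0.735\,g(\theta_3).
\]

If $\theta_3\leq16^\circ$, then $\theta_2\geq74^\circ>\theta_*$, since $(\frac\pi2-\theta_1)+(\frac\pi2-\theta_2)=\theta_3$. As $g(\theta)/\theta$ is nonincreasing,
\[
K\leq1.02\,(\eps+0.03+0.003)\,\theta_3<0.132\,\theta_3\leq0.735\,g(\theta_3).
\]

\subsection{Obtuse triangles}

\mbox{ }\medskip

Assume finally that $\theta_1>90^\circ$, so that $\theta_3<45^\circ$. The triangle $T$ is covered by the two isosceles triangles over its shorter sides. Hence $Z_T\subseteq Z(\theta_2)\cup Z(\theta_3)$. If $\theta_3\geq10^\circ$, then~\eqref{eq:pair} gives
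\[
K\leq1.02\,(0.0135+0.0067+0.0031)<0.0275\leq0.735\,g(\theta_3).
\]

Suppose that $\theta_3\leq10^\circ$, and let $a$ be the corresponding vertex. Each $y\in Z_T$ lies on a chord $[a,a']$, where $a'$ belongs to the arc of length $2\theta_3$ joining the other two vertices. Along this arc, the squared distance to $y$ has second derivative at most $2|y|$, and $|y|^2\leq\eps$ by~\eqref{eq:var}. Hence
\[
|y-a'|^2\geq x^2-\sqrt\eps\,\theta_3^2>0.947^2,\qquad|y-a|>0.952.
\]

Let $\delta$ be the distance from the origin to the chord, and put $t^2=\delta^2+0.003$ with $t>0$. The chord has length at most $2-\delta^2$. So its intersection with $Z_T$ has length at most $0.101-\delta^2=0.104-t^2$, and lies within distance $0.053$ of its midpoint. On this intersection, $|y|\leq t<0.323$ and $|y-a|\leq1.053$. In particular,
\[
P(y,\xi)^s\leq W(t)\leq e^{3.5t}.
\]
The maximum of $(0.104-t^2)e^{3.5t}$ is less than $0.14$. Integrating in polar coordinates around $a$, we obtain
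\[
K\leq1.053\cdot0.14\,\theta_3<0.157\,\theta_3\leq0.735\,g(\theta_3),
\]
where the last inequality comes from the first row of Table~\ref{table}. This proves Proposition~\ref{prop:tri}, and with it Theorems~\ref{theo:A} and~\ref{theo:B}.

\begin{thebibliography}{BV98}

\bibitem[Ah38]{A} L.~Ahlfors, An extension of Schwarz's lemma. \emph{Trans. Amer. Math. Soc.} \textbf{43} (1938), 359--364.

\bibitem[AG37]{AG} L.~Ahlfors and H.~Grunsky, \"Uber die Blochsche Konstante. \emph{Math. Z.} \textbf{42} (1937), 671--673.

\bibitem[BV98]{BV} A.~Baernstein II and J.~Vinson, Local minimality results related to the Bloch and Landau constants. In \emph{Quasiconformal mappings and analysis}, Springer, 1998, 55--89.

\bibitem[BS07]{BS} A.~Bobenko and B.~Springborn, A discrete Laplace--Beltrami operator for simplicial surfaces. \emph{Discrete Comput. Geom.} \textbf{38} (2007), 740--756.

\bibitem[Bo90]{Bo} M.~Bonk, On Bloch's constant. \emph{Proc. Amer. Math. Soc.} \textbf{110} (1990), 889--894.

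\bibitem[BE00]{BE} M.~Bonk and A.~Eremenko, Covering properties of meromorphic functions, negative curvature and spherical geometry. \emph{Ann. of Math.} \textbf{152} (2000), 551--592.

\bibitem[CG96]{CG} H.~Chen and P.~Gauthier, On Bloch's constant. \emph{J. Anal. Math.} \textbf{69} (1996), 275--291.

\bibitem[CS04]{CS} H.~Chen and M.~Shiba, On the locally univalent Bloch constant. \emph{J. Anal. Math.} \textbf{94} (2004), 159--170.

\bibitem[Er53]{E} A.~Erd\'elyi et al., \emph{Higher transcendental functions}, Vol.~I. McGraw-Hill, 1953.

\bibitem[GJ08]{GJ} J.~Giesen and M.~John, The flow complex: a data structure for geometric modeling. \emph{Comput. Geom.} \textbf{39} (2008), 178--190.

\bibitem[He62]{H} M.~Heins, On a class of conformal metrics. \emph{Nagoya Math. J.} \textbf{21} (1962), 1--60.

\bibitem[MS91]{MS} H.~Masur and J.~Smillie, Hausdorff dimension of sets of nonergodic measured foliations. \emph{Ann. of Math.} \textbf{134} (1991), 455--543.

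\bibitem[Mi82]{M} C.~D.~Minda, Bloch constants. \emph{J. Anal. Math.} \textbf{41} (1982), 54--84.

\bibitem[Ra43]{R} H.~Rademacher, On the Bloch--Landau constant. \emph{Amer. J. Math.} \textbf{65} (1943), 387--390.

\bibitem[Xi98]{X} C.~Xiong, Lower bound of Bloch's constant. \emph{Nanjing Daxue Xuebao Shuxue Bannian Kan} \textbf{15} (1998), 174--179.

\bibitem[Ya95]{Y} H.~Yanagihara, On the locally univalent Bloch constant. \emph{J. Anal. Math.} \textbf{65} (1995), 1--17.

\end{thebibliography}

\end{document}
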